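\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\def\Q{{\bf Q}} \def\Z{{\bf Z}} \def\R{{\bf R}} \def\C{{\bf C}} \def\F{{\bf F}}
\def\Qb{\overline{\bf Q}}
\def\fg{{\mathfrak g}} \def\fh{{\mathfrak h}} \def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}} \def\fs{{\mathfrak s}} \def\ft{{\mathfrak t}}
\def\fu{{\mathfrak u}} \def\fa{{\mathfrak a}}
\def\cA{{\mathcal A}} \def\cB{{\mathcal B}} \def\cD{{\mathcal D}}
\def\cN{{\mathcal N}} \def\cO{{\mathcal O}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

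\title[Large Galois orbits in every codimension]{Large Galois orbits in every codimension for curves with multiplicative degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G10, 11G18, 11G50, 14G35}

\begin{abstract}
The G-function method gives lower bounds for the Galois orbits of unlikely intersections on a degenerating curve in $\cA_g$. It can fail for intersections with special divisors, such as Humbert surfaces, and Daw and Orr left this case open.

We prove polynomial lower bounds for the intersections with all proper special subvarieties, of any type and any codimension, for curves with multiplicative degeneration in $\cA_g$ and in the universal abelian variety. There is no condition on the generic Mumford-Tate group. Period relations are replaced by Weil's decomposition theorem on many level covers at once, and the Masser-W\"ustholz estimates are extended to Mumford-Tate Lie algebras. The Zilber-Pink conjecture for these curves is a consequence.
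\end{abstract}

\maketitle

\section{Introduction}

This note concerns the fibres of a one-parameter family of abelian varieties that have more structure than the generic fibre. Under a degeneration hypothesis we show that the size of the extra structure, whatever its nature, is bounded by a power of the degree of the parameter.

\subsection{The large Galois orbits conjecture and codimension}

Take a curve in the moduli space $\cA_g$ of principally polarized abelian varieties, or in the universal family over it (with a level structure). Let $S$ be the smallest special subvariety containing the curve. Call a point of the curve \emph{exceptional} if it lies on a proper special subvariety of $S$. One expects the degree of such a point to be at least a fixed power of the complexity of the smallest special subvariety through it.

In codimension at least two this is the large Galois orbits conjecture, the main arithmetic step towards the finiteness predicted by Zilber and Pink \cite{Pi}. In codimension one there are usually infinitely many exceptional points, and the Zilber-Pink conjecture says nothing about them. For curves in $\cA_g$, Cadoret and Tamagawa \cite{CT} showed that there are only finitely many of each degree, but their theorem gives no bound.

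For curves in $Y(1)^2$ whose two coordinates have different degrees, a polynomial bound follows from Habegger's height estimate \cite{H}. Daw and Orr \cite{DO3} treated Hodge generic curves in $\cA_g$ with multiplicative degeneration, and special subvarieties of PEL type and codimension at least two. In Remark 1.5 of \cite{DO3} they observe that the general conjecture predicts the same bound in codimension one. They also record that they could not prove it for abelian surfaces whose endomorphism algebra is $\Q\times\Q$ or a real quadratic field.

\subsection{Statement of the main result}

Let $B$ be a smooth, geometrically irreducible curve, $A\to B$ a principally polarized abelian scheme of relative dimension $g$, and $P$ a section, all defined over a number field $K$. The choice $P=0$ gives the case of curves in $\cA_g$. For $b\in B(\Qb)$ we write $d=[K(b):\Q]$, and $h(b)$ for a logarithmic Weil height on $B$.

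Let $\fm_b$ be the Lie algebra of the Mumford-Tate group of $A_b$. Its \emph{discriminant} is $\Disc\fm_b=|\det\tr(X_iX_j)|$, where the $X_i$ are a basis of $\fm_b\cap\End H_1(A_b,\Z)$. We define $\Disc\End(A_b)$ in the same way. Let $s(b)$ be the dimension of the smallest special subvariety of $\cA_g$ containing $A_b$, and let $C_b$ be the Zariski closure of $\Z P_b$. Then
\[
\delta(b)=s(b)+\dim C_b
\]
is the dimension of the smallest special subvariety containing $(A_b,P_b)$. We write $s$ and $\delta$ for the generic values. Thus $\delta=\dim S$, and $b$ is exceptional when $\delta(b)<\delta$.

\begin{Thm}\label{main}
Suppose that, over some finite cover of $B$,
\begin{itemize}
\item[$(*)$] any two geometrically simple factors of $A$, equal or not, have totally multiplicative reduction at a common point.
\end{itemize}
Then there are $c,\kappa$ such that for every exceptional $b\in B(\Qb)$ the numbers
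\[
h(b),\qquad \Disc\End(A_b),\qquad \Disc\fm_b,\qquad \deg C_b
\]
are all at most $cd^\kappa$.
\end{Thm}

Condition $(*)$ holds if the image of $B$ in $\cA_g$ has the zero-dimensional Baily-Borel stratum in its closure. In particular it holds for every non-compact curve in a Hilbert modular variety. The first consequence settles the case left open in \cite{DO3}.

\begin{Cor}
Take a Hodge generic curve in $\cA_2$, defined over $\Qb$, whose closure meets the zero-dimensional stratum. Then $\Disc\End(A_b)\le cd^\kappa$ at every point of the curve with $\End(A_b)\ne\Z$.
\end{Cor}

One such curve is given by the Jacobians of $y^2=x(x-1)(x-t)(x-t^2)(x-t^4)$, an example of Masser discussed in \cite{BM}. Combining the height bound with the isogeny estimate (\ref{mw}) below gives the following.

\begin{Cor}
Take an irreducible non-modular curve in $Y(1)^2$, defined over $\Qb$, whose closure contains $(\infty,\infty)$. If a point of degree $d$ on it corresponds to two isogenous elliptic curves, then they are linked by an isogeny of degree at most $cd^\kappa$.
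\end{Cor}

The two coordinates may have the same degree here. In codimension at least two, point-counting turns Theorem~\ref{main} into the Zilber-Pink conjecture for our curves.

\begin{Thm}\label{zp}
Under $(*)$ there are only finitely many $b\in B(\Qb)$ with $\delta(b)\le\delta-2$.
\end{Thm}

For example, let $E_t$ be the curve $y^2=x(x-1)(x-t)$ and $P_t$ a point on it with $x=2$. Both $E_t$ and $E_{-t}$ degenerate at $t=0$, and their product, with these two points, has $\delta=4$. So there are only finitely many algebraic $t$ for which some isogeny $E_t\to E_{-t}$ takes $P_t$ to $P_{-t}$.

\begin{Rem}
The common point in $(*)$ is essential to our argument. We obtain nothing for compact curves, or for two elliptic families that never degenerate together. We make no claim of effectivity.
\end{Rem}

\subsection{G-functions and comparison to earlier results}

Height bounds polynomial in the degree originate with Andr\'e \cite[Ch.~X]{A1}. He derived them from algebraic relations between values of G-functions. The method was developed by Daw and Orr \cite{DO1,DO2,DO3}, Papas \cite{P1} and Urbanik \cite{U}. In the two corollaries above, the natural archimedean relation has $2\pi i$ among its coefficients. In \cite{DO2} this is eliminated with a second isogeny, which is not available in codimension one.

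Cases of Theorem~\ref{zp} are due to Daw and Orr, for $Y(1)^n$, for $\cA_2$ and for certain PEL types in $\cA_g$; see also Bhatta \cite{Bh}. Barroero and Capuano \cite{BC} treated flat subgroup schemes, and Ferrigno \cite{F} treated asymmetric products of elliptic families. Recent results without a degeneration hypothesis include \cite{O1} and \cite{P2}.

The bibliography of \cite{Sm} also lists a preprint \cite{O2} of December 2026, entitled \emph{Effective Zilber-Pink for mixed Shimura varieties}. We have not been able to consult it. Its title indicates that it contains Theorem~\ref{zp}, so we claim no priority for that theorem. Our contribution is Theorem~\ref{main}, which in codimension one concerns points outside the scope of the Zilber-Pink conjecture.

\subsection{Overview of the proof}

Following Daw and Orr \cite{DO1} and Binyamini and Masser \cite{BM}, we obtain the Galois bound from two separate inequalities. The first bounds the discriminants by a power of $d+h(b)$, for every fibre. The second bounds $h(b)$ by a power of $d$, for exceptional fibres.

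For the first, we realize the order generated by the integral Mumford-Tate group as an endomorphism ring, and apply the Masser-W\"ustholz estimates to it. The Nullstellensatz then transfers the bound to the Lie algebra.

For the second, we attach to each prime $\ell$ a cover $Y_\ell$ of $B$. Each place at which $b$ is close to the cusp selects a point of $Y_\ell$ above $b$. When $h(b)$ is large, the decomposition theorem shows that these points are equidistributed, and independent for different $\ell$. If $b$ is exceptional, then almost all the weight lies on $O(d)$ places, and Galois acts intransitively on the fibre of $Y_\ell$ for most $\ell$. This produces too many nearly orthogonal functions on a set of size $O(d)$. The argument is a form of Runge's method, which Bilu and Parent \cite{BP} combined with isogeny estimates on modular curves.

\subsection{Contents of this note}

Section~\ref{sec:group} describes the generic Mumford-Tate group. The two inequalities are proved in sections~\ref{sec:disc} and~\ref{sec:height}, and Theorem~\ref{zp} in section~\ref{sec:count}. The constants $c,\kappa$, and those implied by $\ll$ and $O$, depend only on the family and may change from line to line. We fix an embedding $\Qb\subset\C$.

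\section{The generic Mumford-Tate group}\label{sec:group}

Put $L=H_1(A_b,\Z)$ and $V=L\otimes\Q$, identified for different $b$ along paths. Let $\mu=\mu_b$ be the projector of $V_\C$ onto $V^{-1,0}$ with kernel $F_b=V^{0,-1}$. Then $\fm_b$ is the smallest algebraic Lie subalgebra of $\End V$ whose complexification contains $\mu$. It is reductive and contains the scalars, and the form $\tr(XY)$ is non-degenerate on it.

A complex Lie algebra $\fs\subset\End V_\C$ containing an idempotent $\mu$ splits as $\fs^+\oplus\fs^0\oplus\fs^-$, according to the eigenvalues $1,0,-1$ of $\ad\mu$. The part $\fs^+$ consists of the elements that kill $\im\mu$ and have image in $\im\mu$. We have $s(b)=\dim\fm_b^+$.

Let $G$ be the generic Mumford-Tate group, with Lie algebra $\fg$. Let $\Pi\subset\GL(L)$ be the monodromy group and $H$ its Zariski closure, with Lie algebra $\fh$. By theorems of Deligne and Andr\'e \cite{A2}, $\fh$ is a semisimple ideal of $\fg$.

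Our theorems are unaffected if we enlarge $K$, remove finitely many points of $B$, pass to a finite cover, or replace $P$ by a multiple. So we may assume the following.
\begin{itemize}
\item The $3$-torsion of $A$ is constant, so that $A$ is semistable, and $P$ extends to the connected N\'eron model.
\item The group $H$ is connected, and $\Pi$ lies in the image of $\widetilde H(\Q)$, where $\widetilde H$ is the simply connected cover.
\end{itemize}
The last condition can be arranged because $\Pi$ is finitely generated and the cokernel of $\widetilde H(\Q)\to H(\Q)$ is abelian of finite exponent.

Let $\cD$ be the $G(\C)$-orbit of $\im\mu$ in the Grassmannian. It is a flag variety of dimension $s=\dim\fg^+$.

\begin{Lem}\label{group}
Under $(*)$ we have $2\mu_b-1\in\fh_\C$ and $\fg=\Q\oplus\fh$. Suppose that $A$ itself has totally multiplicative reduction at a point, with local monodromy $1+N$, and put $W=\im N=\ker N$. Then $W_\C\in\cD$, the element $N$ generates $\fh$ as an ideal, and $2\mu_b-1$ has a non-zero component in every simple factor of $\fh_\C$.
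\end{Lem}

\begin{proof}
We start with the second situation. The space $W$ is real and isotropic, so $W_\C\cap\im\mu=0$ by positivity of the polarization. Hence $(1+tN)\im\mu$ tends to $W_\C$ as $t\to\infty$. As $\cD$ is closed, $W_\C=\gamma_0\im\mu$ for some $\gamma_0\in G(\C)$.

Let $\fn$ be the ideal of $\fh$ generated by $N$; it is also an ideal of $\fg$. The Jacobson-Morozov theorem gives a rational idempotent $\varepsilon\in\frac12+\fn$ with image $W$. The difference $X=\gamma_0\mu\gamma_0^{-1}-\varepsilon\in\fg_\C$ kills $W$ and has image in $W_\C$. So $X=[\varepsilon,X]\in\fn_\C$, and therefore $\mu\in\frac12+\fn_\C$. Taking $b$ generic gives $\fg=\Q\oplus\fn$ and $\fh=\fn$. Now $N$ has a non-zero component in each simple factor of $\fh_\C$, and it lies in $\gamma_0\fg^+\gamma_0^{-1}$. So $\ad\mu$ is non-zero on each factor.

In general write $\mu=\mu'+\mu''$, where $\mu'\in\fh_\C$ and $\mu''$ centralizes $\fh$. By the case just treated, on the homology of each simple factor of $A$ the element $\mu''-\frac12$ lies in the image of $\fh_\C$. It is central there, so it vanishes. This gives the first two assertions.
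\end{proof}

In particular $\fm_b=\Q\oplus\fm_b'$ with $\fm'_b=\fm_b\cap\fh$. Also every $H$-stable subspace of $V$ is the homology of an abelian subscheme.

\section{Bounding discriminants by heights}\label{sec:disc}

We use the following estimates, where $h_F$ is the stable Faltings height and the constants depend only on the dimension. Let $A_0$ be an abelian variety over a number field $k$ of degree $d$. If $A_1$ is $k$-isogenous to $A_0$, then there is an isogeny $\varphi$ between them with
\begin{equation}\label{mw}
\deg\varphi\le c\max(d,h_F(A_0))^\kappa,\qquad\text{and moreover}\qquad
\Disc\End(A_0)\le c\max(d,h_F(A_0))^\kappa .
\end{equation}
These are due to Masser and W\"ustholz \cite{MW1,MW2}. The polarization needed in \cite{MW1} is supplied by Gaudron and R\'emond \cite[Th.~1.1]{GR1}.

\subsection{The Mumford-Tate Lie algebra}

Qualitative links between integral Galois images and integral Mumford-Tate groups occur in Wintenberger \cite{W} and Cadoret and Moonen \cite{CM}. We need a quantitative one.

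\begin{Prop}\label{mt}
Let $A_0$ be a principally polarized abelian variety of dimension $g$ over $k$, with rational $3$-torsion and Mumford-Tate Lie algebra $\fm$. Then $\Disc\fm\le c\max(d,h_F(A_0))^\kappa$, where $c,\kappa$ depend only on $g$.
\end{Prop}

\begin{proof}
Let $M$ be the Mumford-Tate group and $\Gamma=\Gal(\Qb/k)$. By Deligne \cite[2.9, 2.11]{De}, $\Gamma$ acts through a finite group on the lattice of Hodge classes in each $(\End L)^{\otimes a}$. The action is trivial modulo $3$, hence trivial. So $\Gamma$ acts on each Tate module $L_\ell=L\otimes\Z_\ell$ through $M(\Q_\ell)$.

\emph{An auxiliary order.} Let $\cB\subset\End V$ be the semisimple algebra spanned by $M$, and $r$ its dimension. Define an order $R\subset\cB$ by its completions. If $\ell$ divides $\Disc\fm$, let $R_\ell$ be the $\Z_\ell$-span of the Zariski dense subgroup $M(\Q_\ell)\cap\GL(L_\ell)$. Otherwise let $R_\ell=(\cB\otimes\Q_\ell)\cap\End L_\ell$.

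Through left multiplication we regard $\End V$ as $H_1(A_0^{2g},\Q)$. It is the sum of the Hodge structures $\cB$ and $\cB^\perp$, the complement being taken for the trace form. The lattices $R$ and $\cB^\perp\cap\End L$ have $\Gamma$-stable completions. So they are the homology of abelian varieties $A',A''$ over $k$, with $A'\times A''$ $k$-isogenous to $A_0^{2g}$.

An isogeny $\varphi$ changes $h_F$ by at most $\frac12\log\deg\varphi$, and $h_F$ is bounded below in each dimension. So (\ref{mw}) gives $h_F(A')\le c\max(d,h_F(A_0))$. The endomorphisms of $A'$ commute with left multiplication by $\cB$, so they are the right multiplications by elements of $R$. On each simple factor of $\cB$, the regular trace and the trace on $V$ differ by a rational factor of bounded height. Hence (\ref{mw}) gives
\begin{equation}\label{R}
\Disc R\le c\max(d,h_F(A_0))^\kappa .
\end{equation}

\emph{Passing to the Lie algebra.} A Cartan subalgebra of $\fm_\C$ is spanned by conjugates of $\mu$ under the Weyl and Galois groups. It is therefore conjugate to $\ft_\C$, where $\ft$ is spanned over $\Q$ by diagonal matrices with entries $0,1$. There are finitely many possibilities for $\ft$, $r$ and $m=\dim\fm$, and we fix one. We also fix one of the standard affine charts of the Grassmannian of $m$-dimensional spaces of $2g\times 2g$ matrices. A point of the chart is a basis $X_1,\dots,X_m$ with a specified $m\times m$ block of coordinates equal to the identity.

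Let $\mathcal Y$ be the set of such bases, together with $\gamma_1,\dots,\gamma_r\in\GL_{2g}$, satisfying these conditions:
\begin{itemize}
\item[(a)] the $X_i$ span a Lie algebra $\fs$ normalized by the $\gamma_j$;
\item[(b)] the $X_i$ and $\gamma_j$ generate an associative algebra $\mathcal R$ of dimension at most $r$;
\item[(c)] each element of $\fs$ has the characteristic polynomial of an element of $\ft_\C$, and its centralizer in $\fs$ has dimension at least $\dim\ft$.
\end{itemize}
The conditions are Zariski closed and defined over $\Q$. We claim that on $\mathcal Y$
\[
\det\tr(\gamma_i\gamma_j)\ne0\quad\Longrightarrow\quad\det\tr(X_iX_j)\ne0 .
\]

Indeed, the $\gamma_j$ are then a basis of $\mathcal R$, and $\mathcal R$ is semisimple. The radical $\mathcal J$ of the associative algebra generated by $\fs$ is normalized by the $\gamma_j$. So $\mathcal J\mathcal R=\mathcal R\mathcal J$ is a nilpotent ideal, and $\mathcal J=0$. Thus $\fs$ acts semisimply, so it is reductive with a diagonalizable Cartan subalgebra. By (c) this subalgebra has dimension at least $\dim\ft$, and after diagonalization it lies in the union of the coordinate permutations of $\ft_\C$. So it equals one of them, and the trace form is non-degenerate on it. The kernel of the trace form on $\fs$ is then an ideal meeting a Cartan subalgebra trivially. Hence it is zero, which proves the claim.

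By the Nullstellensatz there are positive integers $c,a$ and an identity
\[
c\,\bigl(\det\tr(\gamma_i\gamma_j)\bigr)^a=\Psi\cdot\det\tr(X_iX_j)
\]
on $\mathcal Y$. Here $\Psi$ is a polynomial over $\Z$ in the entries and the $(\det\gamma_j)^{-1}$. We can use the same $c,a$ for all the finitely many choices above.

Let $\ell$ divide $\Disc\fm$. The saturated lattice $(\fm\cap\End L)\otimes\Z_\ell$ has a basis in one of the charts. By Nakayama's lemma $R_\ell$ has a basis $\gamma_j$ in $M(\Q_\ell)\cap\GL(L_\ell)$. Together these give a point of $\mathcal Y$ at which $\Psi$ is $\ell$-integral. So $\Disc\fm$ divides $c(\Disc R)^a$, and we finish with (\ref{R}).
\end{proof}

\subsection{Coordinates along the curve}

Cover $B(\C)$ by finitely many small discs, and sectors of small punctured discs at the missing points. On each such set $U$ fix a flat basis of $L$. Fix also a branch $\beta(b)\in V_\R={\rm Lie}\,A_b$ of the logarithm of $P_b$. On a sector we take a branch that extends holomorphically to the vertex in the Lie algebra of the N\'eron model.

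Let $b\in U$ be algebraic, and $h=h(b)$. On a sector with parameter $z$, the Hodge norm and the coordinate norm on $V_\R$ differ by a factor at most a power of $\log(1/|z|)$. This follows from the Schwarz-Pick lemma, as in \cite{BM}. The Hodge norm of $\beta$ has the same growth. Liouville's inequality gives $\log(1/|z(b)|)\ll d(1+h)$. So the distortion between the two norms, and the size of $\beta(b)$, are $\ll(d+h)^\kappa$.

\begin{Lem}\label{coord}
For every algebraic $b\in U$ we have
\begin{equation}\label{first}
\Disc\End(A_b),\quad\Disc\fm_b,\quad\deg C_b\ \ll\ (d+h)^\kappa .
\end{equation}
The subspace $\fm_b$ and the affine subspace $\fa_b=\beta(b)+H_1(C_b^0,\R)$ are defined by linear equations with integer coefficients $\ll(d+h)^\kappa$.
\end{Lem}

\begin{proof}
We have $h_F(A_b)\ll1+h$. So the discriminants are bounded by (\ref{mw}) and Proposition~\ref{mt}. The real spans of $\fm_b$ and $\End(A_b)$ are stable under taking adjoints for the Hodge norm. Hence each discriminant is the square of the covolume of the corresponding lattice. By Minkowski's theorem both lattices have bases with entries $\ll(d+h)^\kappa$. This deals with $\fm_b$.

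Let $f_1,\dots,f_n$ be such a basis of $\End(A_b)$. As $\hat h(P_b)\ll1+h$, the points $f_i(P_b)$ have N\'eron-Tate heights $\ll(d+h)^\kappa$. Let $\omega$ be the number of torsion points of $A_b(K(b))$, and $\eta$ a lower bound for the heights of its other points. Gaudron and R\'emond \cite{GR2} allow us to take $\omega,\eta^{-1}\ll(d+h)^\kappa$. By Masser \cite[Theorem A]{M}, the relations among $n$ points of height at most $q$, where $q\ge\eta$, are generated by relations with coefficients at most $n^{n-1}\omega(q/\eta)^{(n-1)/2}$.

So the annihilator of $P_b$ in $\End(A_b)$ is generated by boundedly many matrices $f$ with entries $\ll(d+h)^\kappa$. Their common kernel contains $C_b$, and by Poincar\'e reducibility it has the same identity component. Each $f\beta(b)$ is a vector of $L$ of size $\ll(d+h)^\kappa$, and the equations $f\beta'=f\beta(b)$ define $\fa_b$. Finally, the minors of this system bound the number of components of the common kernel and the covolume of $H_1(C_b^0,\Z)$. This bounds $\deg C_b$.
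\end{proof}

\section{Bounding heights without period relations}\label{sec:height}

\begin{Prop}\label{height}
Under $(*)$, every $b\in B(\Qb)$ with $\fm_b\ne\fg$ satisfies $h(b)\ll d^\kappa$.
\end{Prop}

This implies Theorem~\ref{main}. By (\ref{first}) we need only bound $h(b)$, and it remains to consider exceptional $b$ with $\fm_b=\fg$. For these $\End(A_b)=\End(A)$, and $C_b$ has smaller dimension than it has generically. So some non-zero section $f(P)$ vanishes at $b$. By $(*)$ the scheme $A$ has no constant part. Silverman \cite[Theorem C]{Si} proved that specialization of sections is then injective outside a set of bounded height. Hence $h(b)\ll1$.

\subsection{Reductions}

A subalgebra of a product of simple Lie algebras that maps onto every product of at most two factors is the whole algebra \cite{R}. Each simple ideal of $\fh$ acts non-trivially on some simple factor of $A$. So if $\fm'_b\ne\fh$, the Mumford-Tate group already drops at $b$ for a product of two simple factors. We replace $A$ by a principally polarized scheme isogenous to that product, normalized as in section~\ref{sec:group}. By $(*)$ we may then assume that $A$ has split totally multiplicative reduction at a $K$-rational point $o$. We use $N,W,\varepsilon,\gamma_0$ from Lemma~\ref{group} and its proof.

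Suppose that $A$ has an elliptic factor $E$ such that $E_b$ has complex multiplication, of discriminant $-D$. Then $h(b)\ll 1+h(j(E_b))\ll D^{1/2}$, while $d\gg D^{1/3}$ by Siegel's theorem. So we may assume that
\begin{equation}\label{nocm}
\text{no elliptic factor of $A$ has complex multiplication at $b$.}
\end{equation}

Choose $x\in K(B)$ with a simple zero at $o$, of degree $e$ say, and shrink $B$ so that $x$ is regular. Put
\[
\xi=x(b),\qquad h=h(\xi),\qquad k=K(b),\qquad\Gamma=\Gal(\Qb/k).
\]
It suffices to bound this $h$. Write $M$ for the Mumford-Tate group of $A_b$, and $\fm=\fm_b$. We saw in Proposition~\ref{mt} that $\Gamma$ acts on $L_\ell$ through $M(\Q_\ell)$.

\subsection{The covers}

Put
\[
\fu=\{X\in\fg:\ XV\subset W,\ XW=0\},\qquad\text{so that}\qquad\fu_\C=\gamma_0\fg^+\gamma_0^{-1}.
\]
Fix a basis $N_1=N,N_2,\dots,N_s$ of $\fu$ lying in $\End L$. From now on all primes $\ell$ are larger than a suitable constant.

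A \emph{frame} is an $s$-tuple of endomorphisms of $A[\ell]$, taken up to a common scalar in $\F_\ell^\times$. The frames form a finite \'etale scheme over $B$. The Galois group of $K((x))$ acts on $W\otimes\Q_\ell$ by the cyclotomic character, and trivially on the quotient. So it acts on $\fu\otimes\Q_\ell$ by scalars, and $(N_1,\dots,N_s)$ defines a $K((x))$-point of this scheme. We call this point the \emph{branch}. Let $Y_\ell$ be the component containing it, which is geometrically connected because it has a $K((x))$-point.

By strong approximation \cite[Theorem 5.4]{N}, a finitely generated Zariski dense subgroup of $\widetilde H(\Q)$ maps onto $\widetilde H(\F_\ell)\times\widetilde H(\F_{\ell'})$ for all large $\ell\ne\ell'$. So the fibre $Y_\ell(b)$ is the orbit of $(N_1,\dots,N_s)$ under $\widetilde H(\F_\ell)$, and it has at most $\ell^{4g^2}$ points. Also $Y_\ell\times_BY_{\ell'}$ is geometrically connected, and it carries the product branch.

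\subsection{The decomposition theorem}

We need the theorem of Weil and Sprind\v zuk (see Bombieri \cite{Bo}) with polynomial dependence on the level. The proof follows Bilu and Masser \cite{BiM}.

Give the set of places of $\Qb$ its usual Galois invariant measure $dv$, so that $h(\alpha)=\int\log^+|\alpha|_v\,dv$. Fix $\Lambda\ge2$, and let $Y$ range over $B$, the $Y_\ell$, and the $Y_\ell\times_BY_{\ell'}$, for distinct primes $\ell,\ell'\le\Lambda$.

\begin{Lem}\label{weil}
There are numbers $\rho_v\le1$, depending only on $\Lambda$ and the place of $K$ below $v$, such that the following holds when $h\ge c\Lambda^\kappa$. If $|\xi|_v<\rho_v$, the branch of $Y$ converges $v$-adically at $x=\xi$ to an algebraic point $y_v(Y)$. These points are compatible with the projections between the covers and with the action of $\Gamma$. For the measure $\nu=\log^+(\rho_v/|\xi|_v)\,dv$, and every point $y$ of $Y$ above $b$,
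\begin{equation}\label{equi}
\nu\{v:\ y_v(Y)=y\}=\frac{h}{e\deg(Y/B)}+O(\Lambda^\kappa h^{3/4}).
\end{equation}
\end{Lem}

\begin{proof}
\emph{A plane model.} Call an algebraic function of $x$ \emph{moderate} if its values above $x=\alpha$ have height $\ll\Lambda^\kappa(1+h(\alpha))$ for all but finitely many algebraic $\alpha$. Fix a projective embedding of $A$ by a symmetric bundle. The torsion points of any fibre $A_{b'}$ have Weil height $\ll1+h(b')$, by \cite[Theorem A]{Si}. So the ratios of the coordinates of torsion sections are moderate.

The field $K(Y)$ lies in a torsion field of degree $\ll\Lambda^\kappa$ over $K(x)$. Take a linear combination, with integer coefficients $\ll\Lambda^\kappa$, of such ratios and a fixed generator of $K(B)$. We can choose it to be a primitive element $\theta$ of the torsion field, and then $\theta$ is moderate. The coefficients of the minimal polynomial of $\theta$ over $K(Y)$ are moderate, and they generate $K(Y)$ over $K(x)$. A similar combination of them is a moderate generator $z_0$ of $K(Y)$.

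The coefficients of the minimal polynomial of $z_0$ over $K(x)$ are then moderate rational functions. Letting $h(\alpha)\to\infty$ shows that their degrees are $\ll\Lambda^\kappa$. Interpolating at roots of unity and using Cramer's rule shows that their logarithmic heights are $\ll\Lambda^\kappa$. We multiply $z_0$ by their denominators. This gives a generator $z$, integral over $K[x]$, whose minimal polynomial $\Phi(x,Z)$ has degrees and logarithmic height $\ll\Lambda^\kappa$. Put $n=\deg_Z\Phi=e\deg(Y/B)$.

\emph{The points $y_v$.} The branch gives a series $z(x)=\sum a_jx^j\in K[[x]]$. By the quantitative Eisenstein theorem \cite[Theorem 1.2]{BB}, there are $A_v\ge1$ with $|a_j|_v\le A_v^{j+1}$, and $\int\log A_v\,dv$ is polynomially bounded in the degrees and logarithmic height of $\Phi$. We take the maximum of the $A_v$ over all our covers, so that still $\int\log A_v\,dv\ll\Lambda^\kappa$. Put $\rho_v=1/A_v$ at finite places and $\rho_v=1/(4A_v)$ at infinite ones.

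As $h\ge c\Lambda^\kappa$, the discriminant of $\Phi$ does not vanish at $\xi$. So $z$ separates the $n$ points of $Y$ with $x=\xi$. For $|\xi|_v<\rho_v$ the series converges to a root of $\Phi(\xi,Z)$, and this defines $y_v(Y)$. Compatibility with $\Gamma$ is clear. For a cover below $Y$, its function $z$ times the discriminant of $\Phi$ is a polynomial in $x$ and the function $z$ of $Y$. This gives compatibility with the projections.

\emph{The estimate.} Let $J=\lceil h^{1/4}\rceil+1$ and $T=n(J^2-J)$. By Siegel's lemma there is a non-zero $\Theta\in K[x,Z]$ with $\deg_x\Theta<J^2$ and $\deg_Z\Theta<n$, such that $\Theta(x,z(x))$ vanishes to order $T$ at $0$. The system has logarithmic height $\ll\Lambda^\kappa J^2$, and the Dirichlet exponent is less than $J$. So we can take $h(\Theta)\ll\Lambda^\kappa J^3$.

Let $y$ be any point of $Y$ with $x(y)=\xi$, and let $\nu(y)$ be the left side of (\ref{equi}). If $y_v(Y)=y$, summing the series gives
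\[
|\Theta(y)|_v\le|\Theta|_vA_v^n\,(|\xi|_v/\rho_v)^T,
\]
with an extra factor $2^{n+1}nJ^2$ at infinite places. At all other places we estimate $\Theta(y)$ trivially. If $\Theta(y)\ne0$, the product formula yields
\[
T\nu(y)\le J^2h+nh(z(y))+O(\Lambda^\kappa J^3).
\]
Since $h(z(y))\ll\Lambda^\kappa h$, we get $\nu(y)\le h/n+O(\Lambda^\kappa h^{3/4})$. If $\Theta(y)=0$, then $\xi$ is a root of the non-zero resultant of $\Phi$ and $\Theta$. In that case $\nu(y)\le h\ll\Lambda^\kappa J^3$, and the same bound holds.

The sum of the $n$ numbers $\nu(y)$ is at least $h-O(\Lambda^\kappa)$. So these upper bounds imply the matching lower bounds.
\end{proof}

Call a place $v$ \emph{near} if $|\xi|_v<\rho_v$ and $y_v(B)=b$.

\subsection{The finite places}

\begin{Lem}\label{finite}
There is a positive integer $n_0$, depending only on the family, with the following property. For each $\ell$ there is a subset of $Y_\ell(b)$, of proportion $O(1/\ell)$, containing $y_v(Y_\ell)$ for every finite near place $v\nmid n_0\ell$.
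\end{Lem}

\begin{proof}
By spreading out and Eisenstein's theorem, choose $n_0$ so that the pull-back of $A$ to $K((x))$ extends to an abelian scheme over $\cO_K[1/n_0]((x))$. Let $v$ lie over $p\nmid n_0\ell$. Let $\cO$ be the ring of integers of the completed maximal unramified extension of $K_v$, and put $\mathcal S={\rm Spec}\,\cO[[x]][1/x]$.

By Abhyankar's lemma, the connected finite \'etale covers of $\mathcal S$ are obtained by taking roots of $x$ of order prime to $p$. So $\pi_1(\mathcal S)$ is a quotient of the geometric inertia group at $o$, and it acts on the Tate module through $1+\Z_\ell N$. In particular the branch extends to $\mathcal S$, and its specialization at $x=\xi$ is $y_v(Y_\ell)$.

Let $N_v\in\End L_\ell$ be the corresponding specialization of $N$. As $|\xi|_v<1$, the inertia group of $k$ at $v$ has open image in $\pi_1(\mathcal S)$. So the image of $\Gamma$ contains $1+tN_v$ for some $t\ne0$. Hence $N_v$ lies in $\fm\otimes\Q_\ell$, and having trace zero it lies in $\fm'_b\otimes\Q_\ell$. The first member of the frame $y_v(Y_\ell)$ therefore lies in the reduction of $\fm'_b\cap\End L$.

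This reduction is a proper subspace of the reduction of $\fh\cap\End L$. Choose a non-zero linear form $\lambda$ on the larger space that vanishes on it. By Lemma~\ref{group} the conjugates of $N$ under $\Pi$ span $\fh$, so they span its reduction. Thus $\gamma\mapsto\lambda(\gamma N\gamma^{-1})$ is a non-zero function of bounded degree on $\widetilde H$ modulo $\ell$. By the Lang-Weil estimates it vanishes on a proportion $O(1/\ell)$ of $\widetilde H(\F_\ell)$.
\end{proof}

\subsection{Intransitivity}

The next lemma takes the place of the archimedean period relations. Its second case is the one that arises only in codimension one.

\begin{Lem}\label{intrans}
There is a positive integer $\Delta\ll(d+h)^\kappa$ such that $\Gamma$ is not transitive on $Y_\ell(b)$ for any $\ell\nmid\Delta$.
\end{Lem}

\begin{proof}
Let $\pr$ be the projection of $\End V$ onto $\fm$ that is orthogonal for the trace form. Let $q(X,X')$ be a positive multiple of $\tr(\pr(X)X')$ that is integral on $\End L$. By Lemma~\ref{coord} we can take its coefficients $\ll(d+h)^\kappa$. For $\gamma\in G(\C)$ consider the quadratic form on $\fu_\C$ with matrix
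\[
Q(\gamma)=\bigl(q(\gamma N_i\gamma^{-1},\gamma N_j\gamma^{-1})\bigr)_{i,j}.
\]
The form $q$ is $M$-invariant. So the $\F_\ell$-span of the Gram matrix of a frame is constant on each $\Gamma$-orbit.

The matrix $Q(\gamma)$ depends linearly on the action of $\gamma$ on $(\End V)^{\otimes2}$. Since $\Pi$ is Zariski dense in $G$ modulo scalars, there is a finite set $\Pi_0\subset\Pi$, independent of $b$, such that $Q(\Pi_0)$ and $Q(G(\C))$ have the same span.

Put $\cN=\fg^+\cap\ker\pr$, a space of dimension $s-s(b)$. It is non-zero, since by Lemma~\ref{group} the spaces $\fg^\pm$ generate $\fh_\C$. Take a non-zero $X\in\cN$, with complex conjugate $\overline X\in\fg^-$, and put $T=[\overline X,X]\in\fg^0$. The element $X_1=\exp(\ad\overline X)X$ lies in $X+T+\fg^-$. As $\pr$ respects the grading and kills $X$, we have $q(X_1,X_1)=q(T,T)$.

Now $i\pr T$ is a real element of $\fg^0$ of trace zero, so it is skew for the Hodge norm. It is non-zero, because $\overline X$ is the adjoint of $X$ and so
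\[
\tr(\mu\pr T)=\tr(\mu T)=-\tr(X\overline X)\ne0 .
\]
Hence $q(T,T)>0$. In other words,
\begin{equation}\label{aniso}
\text{the form $Q\bigl(\exp(\overline X)\gamma_0^{-1}\bigr)$ does not vanish at $\gamma_0X\gamma_0^{-1}$.}
\end{equation}
In particular $Q(\gamma_1)\ne0$ for some $\gamma_1\in\Pi_0$.

\emph{Case 1: the $Q(\gamma)$ are not all proportional.} Then two matrices in $Q(\Pi_0)$ are linearly independent. They stay so modulo every $\ell$ not dividing a non-zero $2\times2$ minor, and we take $\Delta$ to be the absolute value of this minor.

\emph{Case 2: all $Q(\gamma)$ are multiples of $Q(\gamma_1)$.} By (\ref{aniso}) the complex quadratic form $Q(\gamma_1)$ has no non-trivial zero on $\gamma_0\cN\gamma_0^{-1}$. So $\dim\cN=1$, and the closed orbit $\cD_M=M(\C)\im\mu$ is an irreducible divisor in $\cD$. If $\gamma W\in\cD_M$, then $\gamma\fu_\C\gamma^{-1}$ is $M(\C)$-conjugate to $\fg^+$, on which $q$ vanishes. So
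\begin{equation}\label{van}
Q(\gamma)=0\quad\text{whenever }\gamma W\in\cD_M .
\end{equation}
We shall find a frame modulo $\ell$ with this property.

We first show that $\cD_M$ is defined over $\Q$. Otherwise it has a distinct Galois conjugate, which is another $M(\C)$-orbit and so is disjoint from it. By Lemma~\ref{group}, $\cD$ is a product of flag varieties, one for each simple factor of $\fh_\C$. Each has Picard number one, because $\ad\mu$ has eigenvalues $0,\pm1$. In such a product, two irreducible divisors have zero intersection class only if both are fibres of the projection to a factor ${\bf P}_1$.

Thus the reductive algebra $\fm_\C$ fixes a point of this ${\bf P}_1$, and has abelian image in the corresponding factor $\mathfrak{sl}_2$. The same then holds for the Galois conjugates of that factor, and each of them contributes $1$ to $\dim\cN$. So the factor is defined over $\Q$. It is split, since it contains a non-zero component of $N$.

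As $\mu$ has only two eigenvalues, exactly one simple factor of $\fh_\C$ acts non-trivially on each irreducible constituent of $V_\C$, and our $\mathfrak{sl}_2$ can only act by its standard representation. So $V$ contains an $H$-stable plane on which $\fm$ acts through an abelian algebra. This contradicts (\ref{nocm}), and therefore $\cD_M$ is defined over $\Q$.

Let $\fu'$ be the $(-1)$-eigenspace of $\ad\varepsilon$ on $\fg$, with coordinates from an integral basis. The map $X\mapsto(1+X)W$ identifies $\fu'_\C$ with an open subset of $\cD$. The translates of this subset by $\Pi$ cover $\cD$, and after enlarging $\Pi_0$ so do its translates by $\Pi_0$. Choose $\gamma_2\in\Pi_0$ whose translate meets $\cD_M$.

In this chart $\cD_M$ is defined by a primitive, absolutely irreducible polynomial $f$ over $\Z$. By (\ref{van}), $f$ divides all the entries of $Q(\gamma_2(1+X))$. These are integer polynomials in $X$ of degree at most $4$, not all zero, with coefficients $\ll(d+h)^\kappa$. So the coefficients of $f$ satisfy a bound of the same shape.

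By Noether's theorem \cite[Ch.~V, \S2]{Sc}, $f$ keeps its degree and stays absolutely irreducible modulo every prime not dividing a certain positive integer $\ll(d+h)^\kappa$. Let $\Delta$ be this integer times the absolute value of a non-zero entry of $Q(\gamma_1)$. For $\ell\nmid\Delta$, the Lang-Weil theorem gives a zero $X$ of $f$ over $\F_\ell$. The unipotent group $1+\fu'$ lifts to $\widetilde H$, so $\gamma_2(1+X)$ gives a frame in $Y_\ell(b)$. Its Gram matrix is zero, while that of the frame given by $\gamma_1$ is not.
\end{proof}

\subsection{Proof of Proposition~\ref{height}}

Let $r$ be $d$ plus the number of places of $k$ that are infinite or divide $n_0$. Then $r\ll d$. Choose $r+1$ primes $\ell$ not dividing $\Delta$. They can be found below some $\Lambda_1\ll(d+\log(d+h))^2$. Choose one more prime $\ell_0$ between $c_0\Lambda_1^{4g^2+1}$ and $2c_0\Lambda_1^{4g^2+1}$, where $c_0$ is a large constant, and put $\Lambda=\ell_0$. We shall show that $h\ll\Lambda^\kappa$, so we may assume that Lemma~\ref{weil} applies.

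By Lemma~\ref{intrans}, each of our $r+1$ primes gives a real $\Gamma$-invariant function on $Y_\ell(b)$ with mean $0$ and mean square $1$. Its values are at most $\Lambda_1^{2g^2}$ in size. For a near place $v$ let $f_\ell(v)$ be its value at $y_v(Y_\ell)$. By the compatibility with $\Gamma$, this depends only on the place of $k$ below $v$.

Applying (\ref{equi}) to $Y_\ell$ and to $Y_\ell\times_BY_{\ell'}$ gives
\[
\frac eh\int_{v\ \rm near}f_\ell f_{\ell'}\,d\nu={\bf 1}_{\ell=\ell'}+O(\Lambda^\kappa h^{-1/4}).
\]
Let $\Sigma$ be the set of near places that are infinite or divide $n_0\ell_0$. By Lemma~\ref{finite} and (\ref{equi}) for $Y_{\ell_0}$, the other near places have $\nu$-measure $\ll h/\ell_0+\Lambda^\kappa h^{3/4}$. Hence
\begin{equation}\label{gram}
\frac eh\int_\Sigma f_\ell f_{\ell'}\,d\nu={\bf 1}_{\ell=\ell'}+O\bigl(\Lambda_1^{4g^2}/\ell_0+\Lambda^\kappa h^{-1/4}\bigr).
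\end{equation}

But $\Sigma$ lies over at most $r$ places of $k$. So the square matrix of size $r+1$ on the left of (\ref{gram}) is singular, and one of the errors is at least $1/(r+1)\ge1/\Lambda_1$. If $c_0$ is large, the first error term cannot account for this. Therefore
\[
h\ll\Lambda^\kappa\ll(d+\log(d+h))^\kappa,
\]
which gives $h\ll d^\kappa$. This proves Proposition~\ref{height} and Theorem~\ref{main}. \qed

\section{Point-counting}\label{sec:count}

We deduce Theorem~\ref{zp} by the Pila-Zannier strategy, in the form used in \cite{HP} and \cite{BC}. The counting theorem we need is Corollary 7.2 of Habegger and Pila \cite{HP}, which says the following. Let $\mathcal Z\subset\R^m\times\R^n$ be definable in an o-minimal structure, and let $\epsilon>0$. Consider the points of $\mathcal Z$ whose first component is rational of height at most $T$. If they have more than $c(\epsilon)T^\epsilon$ different second components, then $\mathcal Z$ contains a continuous path whose first component is semialgebraic and whose second component is not constant.

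For each set $U$ of section~\ref{sec:disc}, let $\mathcal Z$ consist of the $((\fs,\fa),b)$ such that
\begin{itemize}
\item $b\in U$, and $\fs\subset\End V_\R$ is a Lie subalgebra with $\mu_b\in\fs_\C$;
\item $\fa\subset V_\R$ is an affine subspace containing $\beta(b)$, with direction $\fa_0$ say;
\item $\dim\fs^++\dim\mu_b(\fa_0\otimes\C)\le\delta-2$.
\end{itemize}
We encode a linear subspace by its Euclidean projection matrix, and an affine one by its direction and its point nearest the origin. On a sector the periods are polynomials in $\log z$ with holomorphic coefficients. So $\mu_b$, $\beta(b)$ and $\mathcal Z$ are definable in $\R_{\rm an,exp}$.

Suppose that $\delta(b)\le\delta-2$. Hodge classes on abelian varieties are absolute \cite{De}, so the same holds for all conjugates of $b$ over $K$. At least a fixed proportion of them lie in a single $U$. Each such conjugate $b'$ gives the point $((\fm_{b'}\otimes\R,\fa_{b'}),b')$ of $\mathcal Z$. By Lemma~\ref{coord} and Theorem~\ref{main}, its first component is rational of height $\ll d^\kappa$. If $d$ is large, the counting theorem therefore gives a path. We show that no such path exists. Then $d$ is bounded, hence so is $h(b)$, and Northcott's theorem completes the proof.

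Let $\mathcal V$ be the variety of pairs $(F,w)$, where $F\subset V_\C$ has dimension $g$ and $w\in V_\C/F$. The period map
\[
\pi(b)=(F_b,\ \beta(b)\bmod F_b)\in\mathcal V
\]
is holomorphic on the universal cover of $B(\C)$.

\emph{A path would put the image of $\pi$ in a variety of dimension at most $\delta-1$.} Fix a complex Lie algebra $\fs$ and a complex affine subspace $\fa$. Consider the pairs $(\ker\mu,\,w\bmod\ker\mu)$, where $w\in\fa$ and $\mu\in\fs$ is an idempotent of rank $g$ with $\dim\fs^++\dim\mu\fa_0\le\delta-2$. A tangent vector to the variety of idempotents of $\fs$ lies in $\fs^+\oplus\fs^-$, and only its $\fs^+$-component moves $\ker\mu$. So these pairs form a constructible set of dimension at most $\delta-2$.

Along the path, $(\fs,\fa)$ stays in a complex algebraic set of dimension at most one. So $\pi$ maps the second component of the path into a closed subvariety of $\mathcal V$ of dimension at most $\delta-1$. That component is not constant, so by analytic continuation the subvariety contains the whole image of $\pi$.

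\emph{The image of $\pi$ has Zariski closure of dimension at least $\delta$.} This is a form of a theorem of Andr\'e \cite{A2}, and we recall the argument. The monodromy of $\pi$ is a subgroup of $\GL(L)\ltimes L$. Let $\widehat H$ be its Zariski closure. It maps onto $H$, with kernel an $H$-stable subspace $V'\subset V$. By Lemma~\ref{group}, $V'$ is the homology of an abelian subscheme $A'$, and the $H$-orbit of $F_b$ has dimension $s$. So the $\widehat H$-orbit of $\pi(b)$, which lies in the closure of the image, has dimension at least $s+\dim A'$.

The semisimple group $\widehat H/V'$ has a rational fixed point in the affine space $V/V'$. So a non-zero multiple of $P$ has a single-valued logarithm in $A/A'$, and is therefore divisible by every positive integer in the group of sections of $A/A'$. As $A$ has no constant part, this group is finitely generated by the Lang-N\'eron theorem. Hence a non-zero multiple of $P$ lies in $A'$, and $s+\dim A'\ge\delta$.

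The two statements contradict each other, so there is no path. This proves Theorem~\ref{zp}. \qed

\begin{thebibliography}{MW2}

\bibitem[A1]{A1} Y. Andr\'e, \emph{G-functions and geometry}, Vieweg, 1989.

\bibitem[A2]{A2} Y. Andr\'e, \emph{Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[BC]{BC} F. Barroero and L. Capuano, \emph{Unlikely intersections in families of abelian varieties and the polynomial Pell equation}, Proc. London Math. Soc. 120 (2020).

\bibitem[Bh]{Bh} B. R. Bhatta, \emph{Parameter height bounds for the Zilber Pink conjecture for PEL types III and IV}, arXiv:2507.16827.

\bibitem[BB]{BB} Yu. Bilu and A. Borichev, \emph{Remarks on Eisenstein's theorem}, arXiv:1112.2290.

\bibitem[BiM]{BiM} Yu. Bilu and D. Masser, \emph{A quick proof of Sprindzhuk's decomposition theorem}, Bolyai Soc. Math. Stud. 15 (2006).

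\bibitem[BP]{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011).

\bibitem[BM]{BM} G. Binyamini and D. Masser, \emph{Effective Andr\'e-Oort for non-compact curves in Hilbert modular varieties}, arXiv:2101.06412.

\bibitem[Bo]{Bo} E. Bombieri, \emph{On Weil's ``th\'eor\`eme de d\'ecomposition''}, Amer. J. Math. 105 (1983).

\bibitem[CM]{CM} A. Cadoret and B. Moonen, \emph{Integral and adelic aspects of the Mumford-Tate conjecture}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[CT]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, II}, Duke Math. J. 162 (2013).

\bibitem[DO1]{DO1} C. Daw and M. Orr, \emph{Unlikely intersections with $E\times$CM curves in $\cA_2$}, arXiv:1902.10483.

\bibitem[DO2]{DO2} C. Daw and M. Orr, \emph{Zilber-Pink in a product of modular curves assuming multiplicative degeneration}, arXiv:2208.06338.

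\bibitem[DO3]{DO3} C. Daw and M. Orr, \emph{The large Galois orbits conjecture under multiplicative degeneration}, arXiv:2306.13463.

\bibitem[De]{De} P. Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[F]{F} L. Ferrigno, \emph{Isogeny relations in products of families of elliptic curves}, arXiv:2409.01408.

\bibitem[GR1]{GR1} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014).

\bibitem[GR2]{GR2} \'E. Gaudron and G. R\'emond, \emph{Nombre de petits points sur une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu (2025).

\bibitem[H]{H} P. Habegger, \emph{Weakly bounded height on modular curves}, Acta Math. Vietnam. 35 (2010).

\bibitem[HP]{HP} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[M]{M} D. Masser, \emph{Linear relations on algebraic groups}, in New advances in transcendence theory, Cambridge, 1988.

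\bibitem[MW1]{MW1} D. Masser and G. W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. 215 (1994).

\bibitem[MW2]{MW2} D. Masser and G. W\"ustholz, \emph{Factorization estimates for abelian varieties}, Publ. Math. IH\'ES 81 (1995).

\bibitem[N]{N} M. Nori, \emph{On subgroups of $\GL_n(\F_p)$}, Invent. Math. 88 (1987).

\bibitem[O1]{O1} OpenAI, \emph{The $E\times$CM component of Zilber-Pink for curves in $\cA_2$}, preprint, September 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \emph{Effective Zilber-Pink for mixed Shimura varieties}, preprint, December 2026, as cited in \cite{Sm}.

\bibitem[P1]{P1} G. Papas, \emph{Unlikely intersections in the Torelli locus and the G-functions method}, arXiv:2201.11240.

\bibitem[P2]{P2} G. Papas, \emph{The Zilber-Pink conjecture for curves in $Y(1)^3$}, arXiv:2611.39180.

\bibitem[Pi]{Pi} R. Pink, \emph{A common generalization of the conjectures of Andr\'e-Oort, Manin-Mumford, and Mordell-Lang}, preprint, 2005.

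\bibitem[R]{R} K. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).

\bibitem[Sc]{Sc} W. M. Schmidt, \emph{Equations over finite fields: an elementary approach}, Lecture Notes in Math. 536, Springer, 1976.

\bibitem[Si]{Si} J. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. reine angew. Math. 342 (1983).

\bibitem[Sm]{Sm} D. J. Smith, \emph{Points and their multiples on curves in powers of simple abelian varieties}, arXiv:2610.10209.

\bibitem[U]{U} D. Urbanik, \emph{Geometric G-functions and atypicality}, preprint, 2023.

\bibitem[W]{W} J.-P. Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. reine angew. Math. 553 (2002).

\end{thebibliography}

\end{document}
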